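# Holonomic D-cap-modules: weak holonomicity, finite length, constructibility and tensor products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle the basic structural questions about Bode's holonomic $\widehat{\mathcal D}$-modules over a discretely valued base field. Holonomic complexes have holonomic and weakly holonomic cohomology. If the residue field is uncountable, they are constructible from integrable connections and have finite length on quasi-compact spaces. Both of these properties fail for every countable residue field. Stability under tensor products fails over every base field.

## 1. Introduction

Let $K$ be a complete discretely valued field of mixed characteristic $(0,p)$, with valuation ring $R$, uniformiser $\pi$ and residue field $k$. Let $X$ be a smooth rigid analytic $K$-space. We write $\widehat{\mathcal D}_X$ for the sheaf "D-cap" of Ardakov–Wadsley [AW1], and $\mathbb B^d$ for the closed unit polydisc.

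The analogues of coherent complexes in this theory are the $\mathcal C$-complexes of [Bo1]. Bode [Bo2] calls a $\mathcal C$-complex **holonomic** if it remains a $\mathcal C$-complex under every finite succession of three operations: duality $\mathbb D$, inverse image $f^!$ along smooth morphisms, and local cohomology $R\Gamma_Z$ along divisors.

### Previous results

* Ardakov–Bode–Wadsley [ABW] introduced *weakly holonomic* modules, the coadmissible modules of minimal dimension. These can have infinite length.
* Bode [Bo2] proved that holonomicity is stable under five of the six operations. He left open whether it implies weak holonomicity, passes to cohomology, implies constructibility from integrable connections, and is stable under tensor products.
* Reichardt [Re] proved finite length, on quasi-compact spaces, for modules obtained by extension from holonomic $\mathcal D$-modules. He noted that finite length for Bode's category was unclear.
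* On curves, Hallopeau [Ha] proved finite length and generic $\mathcal O$-coherence for a differently defined class, the sub-holonomic modules.
* Bode–Wiersig [BW] proved that derived pushforwards of Gauss–Manin connections are holonomic. They record that the first two of Bode's questions were still open in September 2026.

### New results

**Theorem A.** *The cohomology modules of a holonomic complex are holonomic and weakly holonomic. The holonomic modules form a Serre subcategory of the coadmissible modules.*

In particular, the higher direct images $R^ij_*\mathcal E^q$ of Gauss–Manin connections studied in [BW] are holonomic and weakly holonomic for every Zariski-open immersion $j$, as expected there.

**Theorem B.** *Suppose that $k$ is uncountable, and let $\mathcal M$ be a holonomic complex on $X$.*

1. *If $X$ is quasi-compact, then $\mathcal M$ is bounded and its cohomology modules have finite length.*
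2. *There are closed analytic subsets $X=X_0\supset X_1\supset\dots\supset X_s=\emptyset$, with $X_1$ nowhere dense, such that each stratum $X_a\setminus X_{a+1}$ is smooth and the $!$-pullback of $\mathcal M$ to it has integrable connections as cohomology modules.*

**Theorem C.** *Suppose that $k$ is finite or countable. Then there is a holonomic module on $\mathbb B^2$ which has infinite length and is not an integrable connection on any nonempty Zariski-open subset.*

Thus over $\mathbb Q_p$ one should require holonomicity to persist after extension of the base field. Indeed, base change of coadmissible modules is exact and faithful. By Theorem B, a module on a quasi-compact space therefore has finite length as soon as its base change to one complete discretely valued field with uncountable residue field is holonomic.

Recall that $\lambda\in K$ has *positive type* if $\sum_{m\ge0,\,m\ne\lambda}z^m/(\lambda-m)$ has positive radius of convergence. Let $\mathcal K_\lambda=j_*(\mathcal O\,x^\lambda)$, where $j:\mathbb B^1\setminus\{0\}\to\mathbb B^1$.

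**Theorem D.** *For $\lambda\in K\setminus\mathbb Q$, the module $\mathcal K_\lambda$ is holonomic if and only if $a\lambda$ has positive type for all $a\in\mathbb Z$. There exist $\lambda,\mu\in\mathbb Z_p$ such that $\mathcal K_\lambda$ and $\mathcal K_\mu$ are holonomic but their derived tensor product over $\mathcal O$ is not.*

### Method

The main work is Theorem B. We interpolate between consecutive Banach completions of $\widehat{\mathcal D}$ using a central parameter $\hbar$ on an annulus. Restriction to very general cubic graphs bounds the microlocal support of the resulting families (§4). The coordinate functions then have characteristic polynomials modulo $\hbar$. These converge as $\hbar\to0$ and give analytic equations for the singularities (§5).

Theorem A is an analogue of Caro's theorem for arithmetic $\mathcal D$-modules [Ca]. The use of hypersurfaces of higher degree is inspired by Beilinson [Be]. The dévissage in §7 follows the pattern of Caro–Tsuzuki [CT]. The Liouville obstruction used in Theorem D is due to Bitoun–Bode [BB].

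## 2. Preliminaries

### 2.1. Results used

We use the standard theory of coadmissible modules [ST, AW1], resolution of singularities [Te], and the conventions of [Bo2]. On an affinoid chart, write the sections of $\widehat{\mathcal D}$ as $\varprojlim D_n$. We call $D_n\otimes M$ the *level $n$* of $M$. A $\mathcal C$-complex is a complex with coadmissible cohomology which, locally, is bounded at each level. It is *0-holonomic* if $R\Gamma_Zf^!\mathcal M$ is a $\mathcal C$-complex for all smooth $f$ and all divisors $Z$.

**(F1)** Holonomic complexes form a triangulated category containing the integrable connections. They are stable under $\mathbb D$, all $R\Gamma_Z$, all $f^!$, and $g_+$ for projective $g$ [Bo2, Theorems 5.10 and 5.12].

**(F2)** $\mathcal C$-complexes form a triangulated category, defined by a local condition and stable under $\mathbb D$, smooth $f^!$ and projective $g_+$. Kashiwara's equivalence and the composition rules hold. Duality commutes with smooth $f^!$ up to shift, and with projective $g_+$. For projective $g$ one has $R\Gamma_Zg_+\cong g_+R\Gamma_{g^{-1}Z}$, and $g_+$ satisfies base change on 0-holonomic complexes [Bo2, Theorem 1.2 and §§2–4].

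**(F3)** If $j$ is the complement of $Z$, there is a triangle $R\Gamma_Z\mathcal M\to\mathcal M\to Rj_*j^*\mathcal M$. If $i:Z\to X$ is a smooth subspace and these are $\mathcal C$-complexes, then $R\Gamma_Z\mathcal M\cong i_+i^!\mathcal M$. For a smooth hypersurface $\{t=0\}$ and any $\mathcal C$-complex $\mathcal M$, the complex $i_*i^!\mathcal M[1]$ is the cone of $t$ on $\mathcal M$ [Bo2, Proposition 3.2 and its proof].

**(F4)** Coadmissible modules are acyclic on affinoids and on their open subsets $\{f\ne0\}$. Derived sections of $\mathcal C$-complexes on these spaces are computed degree by degree. In particular, $j_*j^*$ is exact on coadmissible modules when $j$ is the complement of a divisor [ABW, §10; Bo1].

**(F5)** Weakly holonomic modules form a Serre subcategory, on which $\mathbb D$ is an exact duality. For a closed immersion $i$, a coadmissible module $\mathcal N$ is weakly holonomic if and only if $i_+\mathcal N$ is [ABW, §§6–7].

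We also use that, in characteristic zero, a coherent module with a connection on a smooth space is locally free.

### 2.2. Lattices

A bar denotes reduction modulo $\pi$. Let $\mathcal E$ be a $\pi$-adically complete flat $R$-algebra with $\bar{\mathcal E}$ commutative and of finite type over $k$. Then $\mathcal E$ is noetherian and its finitely generated modules are complete.

A *lattice* in a finitely generated $\mathcal E[1/\pi]$-module $N$ is a finitely generated $\mathcal E$-submodule $L$ spanning $N$. The set
$$S(N)=\operatorname{Supp}\bar L\subset\operatorname{Spec}\bar{\mathcal E},$$
and the lengths of $\bar L$ at its generic points, do not depend on $L$. Passing to a subquotient can only shrink $S(N)$. See [AW0, §3] and [Re, §3.2].

Put $D=\widehat{\mathcal D}(\mathbb B^d)=\varprojlim D_n$, where
$$D_n=D_n^\circ[1/\pi],\qquad D_n^\circ=R\langle x,\xi\rangle,\qquad \xi_i=\pi^n\partial_i\qquad(n\ge1).$$
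Thus $D_n^\circ/\pi^n$ is the commutative ring $(R/\pi^n)[x,\xi]$. For a coadmissible $D$-module $M$ put $M_n=D_n\otimes_DM$. By [Re, §§3.2 and 4.4],
$$M\text{ is weakly holonomic}\iff \dim S(M_n)\le d\ \text{ for all }n\ge1. \tag{2.1}$$

### 2.3. Restriction to graphs

For a $\mathcal C$-complex $\mathcal M$ on $\mathbb B^d$, put
$$\Pi(\mathcal M)=\prod_jH^j(\mathcal M)(\mathbb B^d).$$
This module is coadmissible, since only finitely many factors survive at each level.

Write $x'=(x_2,\dots,x_d)$. For $q\in R[x']$ let $t=x_1-q(x')$, and let $i:H\to\mathbb B^d$ be its zero locus, so that $H\cong\mathbb B^{d-1}$. The operators
$$\partial_j'=\partial_j+q_j\partial_1\qquad(q_j=\partial q/\partial x_j,\ j\ge2)$$
commute with each other and with $t$. Together with $x'$ they generate copies $D'\subset D$ and $D_n'\subset D_n$ of the corresponding algebras of $H$.

**Lemma 2.1.** *Let $\mathcal M$ be holonomic and $M=\Pi(\mathcal M)$. Then $M/tM$ is isomorphic to a closed $D'$-submodule of $\Pi(i^!\mathcal M)$. In particular it is coadmissible.*

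*Proof.* By (F1), $i^!\mathcal M$ is a $\mathcal C$-complex. By (F3) and (F4), there is an exact sequence of continuous $D'$-linear maps $M\xrightarrow{t}M\to\Pi(i^!\mathcal M)\to M$. ∎

## 3. Proof of Theorem A

### 3.1. Weak holonomicity

The assertion is local, so by (F1) and (F5) we may assume $X=\mathbb B^d$. We prove by induction on $d$ that $M=\Pi(\mathcal M)$ is weakly holonomic. We do this simultaneously for polydiscs over all finite unramified extensions of $K$, viewed as smooth $K$-spaces. The case $d=0$ is clear.

Suppose that $S(M_n)$ has an irreducible component $W$ of dimension greater than $d$. Let $L\subset M_n$ be a lattice. Some coordinate, say $x_1$, takes infinitely many values on $W$. For all but finitely many $\bar c\in\bar k$, the element $x_1-\bar c$ is injective on $\bar L\otimes_k\bar k$, and $W\cap\{x_1=\bar c\}$ has dimension at least $d$. After an unramified extension if $k$ is finite, we may choose such a $\bar c$ in $k$. Lift it to $c\in R$ and put $t=x_1-c$.

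The module $Q=L/tL$ is complete and $\pi$-torsion-free. Put $B=k[x',\xi']$. Then $\bar Q$ is a finitely generated $B[\xi_1]$-module whose support has dimension at least $d$.

By Lemma 2.1 and induction, $M/tM$ is weakly holonomic over $D'$. Let $N$ be the image of
$$D_n'\otimes_{D'}(M/tM)\longrightarrow Q[1/\pi].$$
Then $\dim S(N)\le d-1$. Also $N$ is dense, because $M$ is dense in $M_n$. Hence $(N\cap Q)/\pi=\bar Q$. Since $N\cap Q$ is a filtered union of lattices $L_\alpha$ of $N$, we obtain
$$\bar Q=\varinjlim\bar L_\alpha\quad\text{as }B\text{-modules}.$$

Let $\mathfrak p$ be a prime of $B$. If $\dim B/\mathfrak p\ge d$, it follows that $\bar Q_{\mathfrak p}=0$. If $\dim B/\mathfrak p=d-1$, then $\bar Q_{\mathfrak p}$ is a filtered colimit of modules of one fixed finite length, so it has finite length.

Now take $\mathfrak P\in\operatorname{Supp}_{B[\xi_1]}\bar Q$ of dimension at least $d$, and put $\mathfrak p=\mathfrak P\cap B$. The preceding paragraph forces $\dim B/\mathfrak p=d-1$, and it forces the residue field extension $\kappa(\mathfrak P)/\kappa(\mathfrak p)$ to be finite. So $\mathfrak P$ has dimension $d-1$, a contradiction. By (2.1), $M$ is weakly holonomic.

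### 3.2. Cohomology and subquotients

Let $\mathcal H$ be the class of coadmissible subquotients of cohomology modules of holonomic complexes, on all smooth spaces. Its members are weakly holonomic. We check that $\mathcal H$ is stable under three exact functors.

*Smooth pullback.* The functor $f^*$, a shift of $f^!$, is exact and preserves coadmissibility. So it preserves $\mathcal H$.

*Duality.* If $\mathcal M$ is holonomic, then $H^j(\mathbb D\mathcal M)\cong\mathbb DH^{-j}(\mathcal M)$. Indeed, at each level the complex is bounded, and by §3.1 and (F5) the dual of each cohomology module is concentrated in degree zero. So $\mathbb D$ preserves $\mathcal H$.

*Localisation along a divisor.* By (F4), it suffices to prove the following. If $\mathcal N'\subset\mathcal N$ are coadmissible and $j_*j^*\mathcal N$ is coadmissible, then so is $j_*j^*\mathcal N'$.

Work on an affinoid $V$, with $U=\{f\ne0\}$ exhausted by the affinoids $U_a=\{|f|\ge|\pi|^a\}$. The submodule $\mathcal N'(U)=\varprojlim\mathcal N'(U_a)$ of $\mathcal N(U)$ is closed, hence coadmissible. Its localisation to an affinoid $V'\subset V$ is the closure of $\mathcal O(V')\mathcal N'(U)$ in $\mathcal N(U\cap V')$. Since $\mathcal N'(U)$ is dense in each $\mathcal N'(U_a)$, this closure is $\mathcal N'(U\cap V')$, as required.

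The triangulated categories generated by $\mathcal H$ therefore consist of $\mathcal C$-complexes and are stable under the three defining operations. So every member of $\mathcal H$ is holonomic. Stability under extensions follows from (F1). ∎

## 4. A microlocal bound

In §§4–6 the field $k$ is uncountable. Thus any countable family of dense open subsets of an affine space has a common $k$-point.

### 4.1. Interpolating between levels

Let $\mathcal A=R\langle u,v\rangle/(uv-\pi)$. For $n\ge1$ put $\hbar=\pi^nu$. Let $\mathcal E_n=\mathcal A\langle x,\xi\rangle$ be the $\pi$-adically completed Weyl algebra in which $\mathcal A$ is central and
$$[\xi_i,x_j]=\delta_{ij}\hbar.$$
The rule $\partial_i=\xi_i/\hbar$, that is, $\pi^{n+1}\partial_i\mapsto v\xi_i$, defines a homomorphism $D_{n+1}^\circ\to\mathcal E_n$. For a coadmissible $D$-module $M$ put
$$\mathbf M_n=\mathcal E_n[1/\pi]\otimes_{D_{n+1}}M_{n+1}.$$
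Then
$$\mathbf M_n/(u-1)=M_n,\qquad \mathbf M_n/(v-1)=M_{n+1}. \tag{4.1}$$
Let $\Lambda_n(M)\subset\operatorname{Spec}k[x,\xi]$ be the closure of the projection of $S(\mathbf M_n)$.

**Proposition 4.1.** *Let $M$ be coadmissible. Suppose that, for every ordering of the coordinates and every $q\in R[x']$ of degree at most $3$, the $D'$-module $M/(x_1-q)M$ is coadmissible and weakly holonomic. Then $\dim\Lambda_n(M)\le d$ for all large $n$.*

We first prove a lemma in commutative algebra. Let $P$ be the affine $k$-space of polynomials in $x'$ of degree at most $3$. For $q\in P$ put
$$f_1=x_1-q,\qquad f_j=\xi_j+q_j\xi_1\quad(2\le j\le d).$$

**Lemma 4.2.** *Let $G$ be a finitely generated $\bar{\mathcal A}[x,\xi,\xi_1^{-1}]$-module. For $q$ in a dense open subset of $P$:*

(a) *the Koszul complex of $f_1,\dots,f_d$ on $G$ has no higher homology;*

(b) *if the projection of $\operatorname{Supp}G$ to $\operatorname{Spec}k[x,\xi]$ has dimension greater than $d$, then $G/(f_1,\dots,f_d)G\ne0$.*

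*Proof.* (a) For the universal $q$, the elements $f_1,f_2/\xi_1,\dots,f_d/\xi_1$ can replace the constant and linear coefficients of $q$ as polynomial variables. So they form a regular sequence on $G\otimes_kk[P]$. The Koszul complex is thus a $k[P]$-flat resolution of the quotient. By generic flatness, that quotient is flat over a dense open subset of $P$. There the specialised complex has no higher homology.

(b) We work over $\bar k$. Consider the map
$$(x,\xi)\longmapsto(x',x_1,-\xi'/\xi_1)$$
to the space of 1-jets of functions of $x'$. Its fibres are curves. Hence the image of $\operatorname{Supp}G$ contains an irreducible locally closed set $W$ of dimension $d$. It suffices to show that a general $q$ has a 1-jet in $W$.

Let $I\subset W\times P$ consist of the pairs $(w,q)$ such that $w$ is a jet of $q$. Prescribing a jet imposes $d$ independent linear conditions. So $I$ is irreducible of dimension $\dim P$.

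Fix $w_0\in W$, and let $P_0\subset P$ consist of the polynomials having the jet $w_0$. Cubics can interpolate arbitrary 1-jets at two distinct points, in any characteristic: use $l^2$ times affine functions, where $l$ is affine and vanishes at exactly one of the points. Consequently
$$\dim\{(w,q)\in I: q\in P_0,\ w\ne w_0\}\le\dim P_0.$$
So some fibre of $I\to P$ is finite and nonempty. Therefore $I\to P$ is dominant. ∎

### 4.2. Proof of Proposition 4.1

By symmetry it suffices to bound $\Lambda_n\cap\{\xi_1\ne0\}$. For each $n$, choose a lattice $\mathbf L_n\subset\mathbf M_n$ generated by finitely many elements of $M$. Choose $q\in R[x']$ of degree at most $3$ whose reduction satisfies Lemma 4.2 for all the modules $\bar{\mathbf L}_n[\xi_1^{-1}]$. Put $t=x_1-q$ and $N=M/tM$.

**Step 1: a finite-dimensional quotient.** Since $\dim S(N_1)\le d-1$, there is $\eta\in R^{d-1}$ such that $S(N_1)\cap\{\xi'=\bar\eta\}$ is finite. Put $\theta_j=\pi\partial_j'-\eta_j$. Successive approximation in a lattice shows that $N_1/\sum\theta_jN_1$ is finite-dimensional.

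Writing operators with their coefficients on the right, division by the $\theta_j$ gives
$$D'\big/\textstyle\sum\theta_jD'=\mathcal O(H)=D_1'\big/\sum\theta_jD_1'.$$
Since $N_1=D_1'\otimes_{D'}N$, it follows that $N/\sum\theta_jN=N_1/\sum\theta_jN_1$. Thus $tM+\sum\theta_jM$ has finite codimension in $M$.

The quotient of $M$ by the closure of this subspace is finite-dimensional and Hausdorff. So the quotient map is bounded for the seminorm $\|\cdot\|_{n_0}$ defined by a lattice in some $M_{n_0}$. We conclude:

$(*)$ *Every continuous linear map from $M$ to a Banach space which kills $tM+\sum\theta_jM$ is bounded for $\|\cdot\|_{n_0}$.*

**Step 2: a map of this kind.** Fix $n>n_0\ge1$ and write $\mathbf L=\mathbf L_n$. The elements
$$g_1=t,\qquad g_j=(\hbar/\pi)\theta_j\quad(j\ge2)$$
of $\mathcal E_n$ commute. They reduce to $f_1,\dots,f_d$, since $\hbar/\pi\in\pi\mathcal A$.

On $\mathcal E_n/\pi^s$ the derivation $\operatorname{ad}\xi_1$ is nilpotent, so the powers of $\xi_1$ form an Ore set. Put
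$$G_s=(\mathbf L/\pi^s)[\xi_1^{-1}],\qquad Q_s=G_s\big/\textstyle\sum g_jG_s.$$
The sequences $0\to G_{s-1}\xrightarrow{\pi}G_s\to G_1\to0$ are exact. By Lemma 4.2(a), so are the sequences $0\to Q_{s-1}\xrightarrow{\pi}Q_s\to Q_1\to0$. Hence $Q=\varprojlim Q_s$ is a complete $\pi$-torsion-free $\mathcal A$-module with $\bar Q=Q_1$.

The natural map $\mathbf L\to Q$ extends to a continuous $\mathcal A$-linear map $\ell:\mathbf M_n\to Q[1/\pi]$. It kills $t\mathbf M_n$ and each $\theta_j\mathbf M_n$. Give $Q[1/\pi]$ the norm with unit ball $Q$.

**Step 3: vanishing.** Let $m\in M$ be one of the chosen generators of $\mathbf L$. By $(*)$, there is a constant $C$, independent of $\alpha$ and $\beta$, such that
$$\|\ell(\xi^\beta x^\alpha m)\|=\|\hbar^{|\beta|}\ell(\partial^\beta x^\alpha m)\|\le C|\pi|^{(n-n_0)|\beta|}.$$
This is less than $1$ when $|\beta|$ is large. So for large $b$, the submodule $\xi_1^b\bar{\mathbf L}$ maps to zero in $Q_1=\bar{\mathbf L}[\xi_1^{-1}]/(f_1,\dots,f_d)$. Since $\xi_1$ is invertible there, $Q_1=0$. Lemma 4.2(b) now gives $\dim(\Lambda_n\cap\{\xi_1\ne0\})\le d$. ∎

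## 5. Finite length and equations for the singularities

**Proposition 5.1.** *Let $M$ be a coadmissible $D$-module with $\dim\Lambda_n(M)\le d$ for all $n\ge n_0\ge1$. Then $M$ has finite length. Moreover, there is a nonzero $f\in R\langle x\rangle$ such that the sheaf associated with $M$ is an integrable connection on $\{f\ne0\}$.*

*Proof.* **Step 1: a commutative subalgebra.** For a symmetric $d\times d$ matrix $A$, put $\phi=\xi+Ax$. The linear map $\phi$ is finite on $\Lambda_n$ if its kernel misses the points of $\Lambda_n$ at infinity.

These points form a set of dimension at most $d-1$. A point $(x:\xi)$ with $x=0$ is never in the kernel. For $x\ne0$, the condition $Ax=-\xi$ has codimension $d$ among symmetric matrices. So a general $A$ works for a given $n$. Choose a symmetric $A$ over $R$ whose reduction works for all $n\ge n_0$.

Since $A$ is symmetric, the $\phi_i$ commute in $\mathcal E_n$. The subalgebra $\mathcal B=\mathcal A\langle\phi\rangle$ is a regular commutative domain, and
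$$[x_i,b]=-\hbar\,\partial b/\partial\phi_i\qquad(b\in\mathcal B). \tag{5.1}$$
By the choice of $A$ and completeness, every lattice in $\mathbf M_n$ is finite over $\mathcal B$.

**Step 2: constant rank.** Define a continuous derivation $\delta$ of $\mathcal E_n$ by
$$\delta u=u,\qquad\delta v=-v,\qquad\delta\xi_i=\xi_i,\qquad\delta x_i=0.$$
It kills $D_{n+1}^\circ$, so it acts on $\mathbf M_n$. The operator $\nabla=\delta-x^{\mathsf T}Ax/(2\hbar)$ satisfies $[\nabla,u]=u$ and $[\nabla,\phi_i]=\phi_i$.

Together with the operators $-x_i/\hbar$, this gives a connection on the coherent module $\mathbf M_n$ over the smooth connected affinoid $\operatorname{Sp}\mathcal B[1/\pi]$. So $\mathbf M_n$ is projective of constant rank. By (4.1), the modules $M_n$ for $n\ge n_0$ are all projective of the same rank $r$ over $K\langle\phi\rangle$, where now $\phi=\pi^n\partial+Ax$.

Every nonzero $D_n$-subquotient of $M_n$ is finite over $K\langle\phi\rangle$ and carries a connection, so it has positive rank. Hence $M_n$ has length at most $r$. A finite strict chain of coadmissible submodules of $M$ remains strict at all large levels. Therefore **$M$ has length at most $r$**. Assume from now on that $r>0$.

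**Step 3: characteristic polynomials.** Fix $i$. Put $\mathcal B'=R\langle u^{\pm1},\phi\rangle$, and let $O$ be the discrete valuation ring $\mathcal B'_{(\pi)}$. The two boundary circles of the annulus give maps $\alpha,\beta:\mathcal B\to\mathcal B'$, fixing $\phi$, with
$$\alpha(u,v)=(u,\pi/u),\qquad\beta(u,v)=(\pi u,1/u).$$
These are the completed localisations at $u$ and at $v$. Completing the corresponding localisations of a lattice gives
$$\mathcal B'\otimes_\alpha\mathbf M_n=M_n\langle u^{\pm1}\rangle,\qquad \mathcal B'\otimes_\beta\mathbf M_n=M_{n+1}\langle u^{\pm1}\rangle.$$
Here $\phi$ acts on $M_n\langle u^{\pm1}\rangle$ as $\pi^nu\partial+Ax$.

Choose an $x_i$-stable $O$-lattice in $\operatorname{Frac}(O)\otimes_{\mathcal B'}M_n\langle u^{\pm1}\rangle$. By (5.1), $x_i$ acts $O$-linearly on it modulo $\pi^n$. Let $\chi_n\in(O/\pi^n)[z]$ be its characteristic polynomial.

This polynomial does not depend on the lattice. Indeed, two lattices have bases which differ by a diagonal matrix of powers of $\pi$. Since $x_i$ is $K$-linear, its matrices in these two bases are conjugate.

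Now take a lattice in $\mathbf M_n$ and let $\mathbf L$ be its reflexive hull over $\mathcal B$. This is the intersection of its localisations at primes of height one, so it is still $x_i$-stable. Since $\mathcal B$ is regular, $\mathbf L$ is locally free outside a closed set of codimension at least $3$.

Thus the characteristic polynomial of $x_i$ on $\mathbf L/\pi^n$ is defined outside a closed set of codimension at least $2$ in the Cohen–Macaulay scheme $\operatorname{Spec}\mathcal B/\pi^n$. It therefore extends to a polynomial $\Psi_n\in(\mathcal B/\pi^n)[z]$. By independence of the lattice,
$$\chi_n=\alpha(\Psi_n),\qquad\chi_{n+1}\equiv\beta(\Psi_n)\pmod{\pi^n}. \tag{5.2}$$

**Step 4: convergence.** Write
$$\chi_n=\sum_{j\in\mathbb Z}c_{n,j}u^j,\qquad \Psi_n=p_0+\sum_{j>0}(p_ju^j+p_{-j}v^j),$$
with coefficients in $(R/\pi^n)[\phi,z]$. Comparing coefficients in (5.2) gives, for $j>0$,
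$$c_{n+1,0}\equiv c_{n,0},\qquad c_{n+1,j}\equiv\pi^jc_{n,j},\qquad c_{n,-j}\equiv\pi^jc_{n+1,-j}\pmod{\pi^n}.$$

The first congruence shows that the $c_{n,0}$ converge to a polynomial $P_i\in R\langle\phi\rangle[z]$, monic of degree $r$. The second gives $c_{n,j}\equiv0\pmod{\pi^{n-n_0}}$, by induction on $n$. Iterating the third gives $c_{n,-j}=0$. Hence
$$\chi_n\equiv P_i\pmod{\pi^{n-n_0}}, \tag{5.3}$$
and $P_i$ depends on neither $n$ nor $u$.

**Step 5: a homogeneous ideal.** As in Step 3, choose a lattice $L_n\subset M_n$ which is reflexive over $R\langle\phi\rangle$. Then $\bar L_n$ is torsion-free over $k[\phi]$, so its associated primes in $k[x,\xi]$ all have dimension $d$.

The lattice $L'=L_n\langle u^{\pm1}\rangle$ is commensurable with $\mathcal B'\otimes_\alpha\mathbf L$, so it is finite over $\mathcal B'$. All associated primes of $\bar L'=\bar L_n[u^{\pm1}]$ have dimension $d+1$. So $\bar L'$ is torsion-free over $\bar{\mathcal B}'$, and $L'/\pi^n$ embeds in $O\otimes_{\mathcal B'}L'/\pi^n$. By Cayley–Hamilton, $\chi_n(x_i)$ kills $L'/\pi^n$.

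From now on we form functions of $x$ and $\xi$ in the commutative Tate algebra. They act on $L_n/\pi^n$ through $D_n^\circ/\pi^n$. Put
$$F_i(x,\xi)=P_i(\xi+Ax,\ x_i).$$
By (5.3), $F_i(x,u\xi)$ kills $(L_n/\pi^{n-n_0})[u^{\pm1}]$. Let $J\subset R\langle x\rangle[\xi]$ be the ideal generated by the components of $F_1,\dots,F_d$ which are homogeneous in $\xi$. Comparing powers of $u$ gives
$$J\cdot(L_n/\pi^{n-n_0})=0\qquad(n\ge n_0). \tag{5.4}$$

Let $T=K\langle x,\xi\rangle=K\langle x,\phi\rangle$. Its ideals are closed, so $JT$ contains the $F_i$. Since the $P_i$ are monic, $T/JT$ is finite over $K\langle\phi\rangle$. Thus $\dim T/JT\le d$.

We claim that there are $0\ne f\in R\langle x\rangle$ and $b\ge1$ such that
$$f\xi^\gamma\in J\qquad\text{whenever }|\gamma|=b. \tag{5.5}$$
Otherwise $J$ defines a cone of positive dimension over $\operatorname{Frac}K\langle x\rangle$. Then $J$ lies in a prime of $K\langle x\rangle[\xi]$ strictly contained in $(\xi)$. So $K\langle x\rangle[\xi]/(J)$ has dimension at least $d+1$ at the origin. Its completed local ring there is that of $T/JT$, a contradiction.

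**Step 6: coherence.** Fix $a\ge0$ and let $U=\{|f|\ge|\pi|^a\}$. Let $\mathcal U\subset\mathcal O(U)$ be the formal model generated by $x$ and $\pi^a/f$. It is stable under the $\pi^a\partial_i$. For $n\ge a$ the ring $D_n^\circ(U)=\mathcal U\langle\pi^n\partial\rangle$ is commutative modulo $\pi^{n-a}$.

Let $L_n(U)$ be the lattice generated by $L_n$ in $M_n(U)=D_n(U)\otimes_{D_n}M_n$. Suppose $n\ge n_0+a+b$ and $|\gamma|=b$. By (5.4) and (5.5), $\xi^\gamma$ sends the generators of $L_n(U)$ into $\pi^bL_n(U)$. By commutativity modulo $\pi^b$,
$$\xi^\gamma L_n(U)\subset\pi^bL_n(U).$$

This has two consequences. First, $L_n(U)$ is finite over $\mathcal U$, since this holds modulo $\pi$. Second, the monomials in $\xi/\pi=\pi^{n-1}\partial$ are uniformly bounded on $M_n(U)$. So the action on $M_n(U)$ extends to $D_{n-1}(U)$.

The transition map $M_n(U)\to M_{n-1}(U)$ therefore has a left inverse. It also has dense image, and for large $n$ its target is finite over $\mathcal O(U)$. Hence it is bijective for large $n$. So $\varprojlim M_n(U)$ is finite over $\mathcal O(U)$, and the sheaf is an integrable connection on $U$. As $a$ varies, these affinoids form an admissible covering of $\{f\ne0\}$. ∎

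## 6. Proof of Theorem B

Let $\mathcal M$ be a holonomic complex on $\mathbb B^d$. By Lemma 2.1 and Theorem A, Propositions 4.1 and 5.1 apply to $\Pi(\mathcal M)$. So $\mathcal M$ is bounded, and its cohomology modules have finite length and are integrable connections on a dense Zariski-open subset.

For (1), cover $X$ by finitely many affinoids, embed each in a polydisc, and use (F1) and Kashiwara's equivalence. The length on $X$ is at most the sum of the lengths on the members of the covering.

We prove (2) in three steps.

**Step 1.** *Let $V\subset X$ be affinoid and let $Z\subset V$ be an irreducible closed analytic subset. Then the $!$-pullback of $\mathcal M$ to some dense smooth Zariski-open subset of $Z$ has integrable connections as cohomology.*

Take a projective resolution $\sigma:\tilde Z\to Z$ and a Noether normalisation $Z\to\mathbb B^e$. The composite $g:\tilde Z\to\mathbb B^e$ is projective. It is finite étale over a dense Zariski-open subset, and there $g_+$ is the exact functor $g_*$. Apply the polydisc case to the holonomic complex $g_+\sigma^!\mathcal M$.

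**Step 2.** *Let $\mathcal N$ be a holonomic module. Let $\Sigma(\mathcal N)$ be the set of points having no neighbourhood on which $\mathcal N$ is an integrable connection. Then $\Sigma(\mathcal N)$ is a nowhere dense closed analytic subset, and $\mathcal N$ is an integrable connection on its complement.*

Work on a connected affinoid $V$. By Step 1 and noetherianity, there is a smallest closed analytic subset $Z\subsetneq V$ off which $\mathcal N$ is an integrable connection, of rank $r$ say. We must show $Z\subset\Sigma(\mathcal N)$.

Suppose that $\mathcal N$ is an integrable connection near a point of a component $Z_1$ of $Z$. Choose $i:S\hookrightarrow V$, with $S$ dense and Zariski-open in $Z_1$, as in Step 1 and disjoint from the other components. Since $S$ is connected and meets every neighbourhood of that point, $Li^*\mathcal N$ is a connection $E$ of rank $r$ in degree zero.

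By Kiehl's tubular neighbourhood theorem [Ki, 1.18], we may work on an affinoid $S'\times\mathbb B^c$ in which $S$ is $S'\times\{0\}$. Let $t$ denote the normal coordinates. Consider the Taylor map
$$m\longmapsto\sum_\gamma(\partial_t^\gamma m)|_{t=0}\;\frac{t^\gamma}{\gamma!}.$$
The restriction map to $E$ is continuous, so it is bounded for the seminorm of some level. Hence the series converges on a smaller tube that does not depend on $m$. On that tube it defines a morphism of coadmissible modules $\mathcal N\to\mathrm{pr}^*E$, which becomes an isomorphism after applying $Li^*$.

Its cokernel is a connection vanishing on $S'$, so it is zero. By comparison of ranks, its kernel is supported on $S'$. The kernel is killed by $Li^*$, so it is zero by Kashiwara's equivalence. Thus $\mathcal N$ is an integrable connection on $V\setminus(Z\setminus S)$. This contradicts the minimality of $Z$.

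**Step 3.** Given $X_a$, let $\sigma$ be a resolution of the union of its components of top dimension. Let $X_{a+1}$ be the union of the other components, the singular locus, and the sets $\sigma(\Sigma(H^j\sigma^!\mathcal M))$. By (1), this union is locally finite. By Step 2 and properness of $\sigma$, it is a closed analytic subset of smaller dimension. Iterating gives the stratification. ∎

## 7. The counterexamples

### 7.1. A dévissage lemma

Fix a smooth affinoid $X$. In this subsection, $W$ and $W'$ denote smooth $X$-spaces that are projective over smooth affinoid $X$-spaces.

Suppose that some of these spaces, including $X$, are declared *good*. Suppose that each good $W$ carries two $\mathcal C$-complexes $G_W^\pm$ satisfying the following conditions, where isomorphisms are up to shift.

**(G1)** $\mathbb DG_W^\pm\cong G_W^\mp$. If $f:W'\to W$ is smooth, then $W'$ is good and $f^!G_W^\pm\cong G_{W'}^\pm$.

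**(G2)** For each nonempty closed analytic $Z\subset W$, there are a closed analytic $Z'\subset Z$ and a projective morphism $\sigma:W'\to W$, with $W'$ good or empty, such that:

* both $Z'$ and $\sigma^{-1}Z'$ have dimension less than $\dim Z$;
* $R\Gamma_ZG_W^\pm\cong\sigma_+G_{W'}^\pm$ on $W\setminus Z'$.

Let $\mathcal T(W)$ be the triangulated category generated by all $\sigma_+G_{W'}^\pm$, with $W'$ good and $\sigma:W'\to W$ projective. It consists of $\mathcal C$-complexes, and these categories are stable under projective direct images.

**Lemma 7.1.** *The categories $\mathcal T(Y)$, for smooth affinoid $X$-spaces $Y$, are stable under duality, smooth pullback and local cohomology. In particular, $G_X^\pm$ is holonomic.*

*Proof.* We first show that $R\Gamma_ZG_W\in\mathcal T(W)$ for good $W$, by induction on $\dim Z$. Let $j$ be the complement of $Z'$. By (G2), the triangles
$$R\Gamma_{Z'}G_W\to R\Gamma_ZG_W\to Rj_*j^*R\Gamma_ZG_W,$$
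$$\sigma_+R\Gamma_{\sigma^{-1}Z'}G_{W'}\to\sigma_+G_{W'}\to Rj_*j^*\sigma_+G_{W'}$$
have isomorphic third terms. Their first terms lie in $\mathcal T(W)$ by induction. The claim follows.

By (F2), this gives stability under local cohomology. Together with (G1), it also shows that each $G_W$ is 0-holonomic. Base change and (G1) then give stability under smooth pullback. Stability under duality follows from $\mathbb D\sigma_+\cong\sigma_+\mathbb D$ and (G1). The last assertion follows because being a $\mathcal C$-complex is a local condition. ∎

The stability assertion and its proof apply equally to sequences of complexes $(G_{W,m}^\pm)_m$, considered up to finitely many terms, provided that $Z'$, $\sigma$ and the shifts do not depend on $m$.

### 7.2. Proof of Theorem D

We use two results of Bitoun–Bode [BB, Theorems 1.2 and 1.3]:

* If the $b$-functions of a set of generators of a meromorphic connection $N$ have only roots of positive type, then $j_*j^*N$ is coadmissible and equals $\widehat{\mathcal D}\otimes_{\mathcal D}N$.
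* $\mathcal K_\nu$ is coadmissible if and only if $\nu$ has positive type.

Suppose that $\mathcal K_\lambda$ is holonomic. Pull it back along $x\mapsto x^{|a|}$, dualise if $a<0$, and apply $j_*j^*$. This shows that $\mathcal K_{a\lambda}$ is coadmissible for $a\ne0$, so $a\lambda$ has positive type.

Conversely, suppose that $\lambda\notin\mathbb Q$ and that all $a\lambda$ have positive type. Take $X=\mathbb B^1$, so that an $X$-space $W$ carries a function $h$. Call $W$ good if it is admissibly covered by affinoids with étale coordinates $z$ in which
$$h=e\,z_1^{a_1}\cdots z_s^{a_s},\qquad e\text{ a unit},\quad a_i\ge1.$$
Put $G_W^\pm=j_*(\mathcal O\,h^{\pm\lambda})$, where $j$ is the inclusion of $\{h\ne0\}$.

*Coadmissibility and (G1).* On a chart, we may twist by the rank one connection $e^{-\lambda}$ and so assume $e=1$. Applying $\partial_1\cdots\partial_s$ shows that the roots of the $b$-function of $h^\lambda$ along $z_1\cdots z_s$, in the convention of [BB], are among the $a_i\lambda$. Since $a_i\lambda\notin\mathbb Z$, we obtain
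$$G_W^+=\widehat{\mathcal D}\otimes_{\mathcal D}\mathcal O[1/h]h^\lambda=\widehat{\mathcal D}\Big/\Big(\sum_{i\le s}\widehat{\mathcal D}(z_i\partial_i-a_i\lambda)+\sum_{i>s}\widehat{\mathcal D}\partial_i\Big).$$

The displayed operators commute and their symbols form a regular sequence. Since $\widehat{\mathcal D}$ is flat over $\mathcal D$ [Bo0, Lemma 4.14], their Koszul complex is a free resolution. Transposition replaces $a_i\lambda$ by $-a_i\lambda-1$. So $\mathbb DG_W^+\cong G_W^-$ locally. The same presentation gives compatibility with smooth pullback locally.

In particular, the dual and the pullback are each isomorphic, by the adjunction map, to the direct image of their restriction to $\{h\ne0\}$. On that open set the isomorphisms are canonical. So they hold globally.

*Condition (G2).* Let $Z_1$ be the union of the top-dimensional components of $Z$ on which $h$ does not vanish identically. Let $Z'$ be the union of the lower-dimensional components of $Z$, the singular locus of $Z_1$, and $Z_1\cap\{h=0\}$. Choose a projective resolution $\sigma:W'\to Z_1$, with $W'$ good, which is an isomorphism off $Z'$.

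Components contained in $\{h=0\}$ do not affect $R\Gamma_ZG_W^\pm$, because $G_W^\pm$ is a direct image from $\{h\ne0\}$. So, off $Z'$, both complexes in (G2) are supported on the smooth subspace $Z_1\setminus Z'\subset\{h\ne0\}$. They agree by (F3), applied to the integrable connection $\mathcal O\,h^{\pm\lambda}$.

By Lemma 7.1, $\mathcal K_\lambda=G_X^+$ is holonomic.

*The tensor product.* For fixed $a\ne0$, the Haar measures of the sets $\{\lambda\in\mathbb Z_p:|a\lambda-m|\le|p|^m\}$ are summable in $m$. By Borel–Cantelli, the set
$$\Omega=\{\lambda\in\mathbb Z_p\setminus\mathbb Q: a\lambda\text{ has positive type for all }a\in\mathbb Z\}$$
has full measure. Take $\nu\in\mathbb Z_p$ not of positive type [BB, §3]. Choose $\lambda\in\Omega\cap(\nu-\Omega)$ and put $\mu=\nu-\lambda$.

Then $\mathcal K_\lambda$ and $\mathcal K_\mu$ are holonomic. Their tensor product restricts to $\mathcal O\,x^\nu$ on the punctured disc. Applying $Rj_*j^*$ to it gives $\mathcal K_\nu$, which is not coadmissible. So the tensor product is not holonomic. ∎

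### 7.3. Proof of Theorem C

Let $X=\mathbb B^2$, with coordinates $x,y$. We place modules on infinitely many curves that accumulate only at the Gauss point. The following form of Sard's theorem says that this point is never a critical value.

**Lemma 7.2.** *Let $\varphi:W\to X$ be a morphism from a quasi-compact smooth space. There are $h\in R[x,y]$ with $\bar h\ne0$, and $\rho<1$, such that $|h\circ\varphi|<\rho$ wherever $\varphi$ is not smooth.*

*Proof.* Taking products over a finite covering, we may assume that $W$ is affinoid. Let $B$ be the reduced affinoid algebra of the locus $dx\wedge dy=0$, and let $\tilde B$ be its canonical reduction. It suffices to show that $k[x,y]\to\tilde B$ is not injective.

Suppose it is injective. Then it stays injective modulo some minimal prime. Let $F$ be the completed residue field of the corresponding Shilov point [Ber, §2.4]. It is discretely valued, its residue field is finitely generated over $k$, and $\bar x,\bar y$ are algebraically independent there.

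Complete $\bar x,\bar y$ to a transcendence basis and lift it. Then $F$ is a finite extension of the Gauss completion of a field $K(x,y,z_3,\dots,z_e)$. The extension is separable, since the characteristic is zero. So $\partial/\partial x$ and $\partial/\partial y$ extend to continuous derivations of $F$. Hence $dx\wedge dy\ne0$ in $\Omega^2_W\otimes F$, contradicting the definition of $B$. ∎

**Null sequences.** Call a sequence $(\mathcal N_m)$ of $\mathcal C$-complexes *null* if $\prod_mH^j(\mathcal N_m)$ is coadmissible for each $j$. Since the rings $D_n$ are noetherian, this is equivalent to the following condition: on each affinoid chart, at each level and in each degree, almost all terms have zero cohomology.

Nullity is a local condition and is stable under cones. If $(\mathcal N_m)$ is a null sequence of modules and $\Phi$ is an additive functor preserving $\mathcal C$-complexes, then $(\Phi\mathcal N_m)$ is null. Indeed, every finite sum of the $\Phi\mathcal N_m$ is a direct summand of $\Phi(\prod\mathcal N_m)$, and noetherianity applies at each level.

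**The construction.** Since $k$ is countable, we can choose $h_1,h_2,\ldots\in R[x,y]$ whose reductions enumerate the nonzero polynomials. Put
$$w_m=y(h_1\cdots h_m)^p-1,\qquad C_m=\{w_m=0\}\subset X.$$
The curve $C_m$ is nonempty. It is smooth, because
$$y\,\partial_yw_m-w_m\equiv1\pmod\pi. \tag{7.1}$$
On $C_m$ we have $|h_i|=1$ for all $i\le m$. Therefore:

$(**)$ *If $h\in R\langle x,y\rangle$ and $\bar h\ne0$, then $|h|=1$ on $C_m$ for almost all $m$.*

Let $\mathcal M_m^\pm$ be the direct image on $X$ of the connection $(\mathcal O_{C_m},\,d\pm\pi^{-m}dx)$. These modules are nonzero, holonomic and dual to each other. The module $\mathcal M_m^\pm$ has a generator $e$ with
$$w_me=0,\qquad \big((\partial_yw_m)\partial_x-(\partial_xw_m)\partial_y\big)e=\pm\pi^{-m}(\partial_yw_m)e.$$
At a level $n<m$, the reduction of the lattice generated by $e$ is killed by both $w_m$ and $\partial_yw_m$. It is zero by (7.1). So both sequences $(\mathcal M_m^\pm)$ are null, and
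$$\mathcal M=\prod_m\mathcal M_m^+$$
is coadmissible.

**$\mathcal M$ is holonomic.** Declare every $\varphi:W\to X$ as in §7.1 to be good, and put $G_{W,m}^\pm=\varphi^!\mathcal M_m^\pm$.

Choose $h$ and $\rho\in\sqrt{|K^\times|}$ as in Lemma 7.2. The sets $\{|h\varphi|\le\rho\}$ and $\{|h\varphi|\ge\rho\}$ form an admissible covering of $W$. On the first, almost all $G_{W,m}^\pm$ vanish by $(**)$. On the second, $\varphi$ is smooth. So $(G_{W,m}^\pm)_m$ is null, and almost all its terms are modules placed in one fixed degree.

For almost all $m$, the support of $G_{W,m}^\pm$ lies in the smooth locus of $\varphi$. Hence (G1) holds for almost all $m$, by (F2). Condition (G2) follows from (F3), on taking $\sigma$ to be a resolution of the top-dimensional part of $Z$.

The categories $\mathcal T(Y)$ of sequences therefore consist of null sequences. Let $\Phi$ be any composite of the functors $\mathbb D$, smooth pullback $f^*$ between affinoids, and localisation $j_*j^*$ along divisors. By Lemma 7.1, the sequence $(\Phi\mathcal M_m^+)_m$ is null. By Theorem A, it consists of weakly holonomic modules.

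Each of the three functors commutes with products of such null sequences. For $j_*j^*$ this holds because sections commute with products. For $\mathbb D$ and $f^*$ it holds because they are computed level by level, and only finitely many factors survive at each level. By induction on the length of the composite,
$$\Phi\mathcal M=\prod_m\Phi\mathcal M_m^+,$$
which is coadmissible. By (F3) and locality, $\mathcal M$ is holonomic.

**Failure of finiteness.** The module $\mathcal M$ contains the strictly increasing sequence of direct summands $\bigoplus_{m\le s}\mathcal M_m^+$. So it has infinite length.

Suppose that $\mathcal M$ were an integrable connection on $\{f\ne0\}$, where $f$ has Gauss norm $1$. On that set each summand $\mathcal M_m^+$ would be a vector bundle supported on a curve, hence zero. So $f$ would vanish on every $C_m$, contradicting $(**)$. ∎
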